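\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Pol}{\mathcal P}
\newcommand{\n}{\mathfrak n}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fin}{Fin}

\begin{document}

\title[Periodic traces determine smooth cocycles]
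{Periodic traces determine smooth irreducible cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an irreducible $C^\infty$ linear cocycle over a transitive Anosov
diffeomorphism is determined, up to $C^\infty$ cohomology, by the traces of its
periodic data. No fiber bunching is assumed, and nothing is assumed about matrices
conjugating the periodic data. For an arbitrary smooth cocycle the traces determine
the composition factors over an open dense set. As an application, a transitive
$C^\infty$ Anosov diffeomorphism with constant periodic eigenvalues, on any closed
manifold, is topologically conjugate to an affine automorphism of an infranilmanifold.
The proofs rest on a Zariski density theorem for the periodic data in the smooth
algebraic hull, which we obtain by polynomial interpolation in place of holonomies.
\end{abstract}

\maketitle

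%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

Let $f:M\to M$ be a hyperbolic system and let $\A$ and $\B$ be linear cocycles over $f$,
that is, automorphisms of vector bundles $E$ and $E'$ which cover $f$. We write
$\A(x,n):E_x\to E_{f^nx}$ for the iterates. The cocycles are {\em cohomologous}
if there is a bundle isomorphism $C:E'\to E$ with
$$
\A(x,1)=C(fx)\,\B(x,1)\,C(x)^{-1}\qquad\text{for all }x\in M .
$$
In this case their return maps at each periodic point are conjugate, and in particular
\begin{equation}\label{traces}
\tr\A(p,n)=\tr\B(p,n)\qquad\text{whenever } f^np=p,\ n\in\N .
\end{equation}
A central problem of non-Abelian Liv\v{s}ic theory is to decide when the conjugacy
classes of the return maps determine the cocycle.

Liv\v{s}ic \cite{Liv} solved this problem for scalar cocycles, and Kalinin \cite{K}
solved it for arbitrary H\"older matrix cocycles when $\B$ is the identity.
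The comparison of two cocycles does not reduce to that case. Parry \cite{P} and
Schmidt \cite{Sch} studied it for compact groups and for cocycles of bounded distortion.
For fiber bunched cocycles, Backes \cite{Ba} and Sadovskaya \cite{S2} obtained cohomology
when the return maps are equal, and Sadovskaya also when they are conjugate by matrices
$C(p)$ which are H\"older continuous at one periodic point. Cocycles whose periodic
spectrum is constant or nearly so are treated in the recent papers \cite{DG,KS,W},
and \cite{KS} gives an account of the present state of the problem.
The result closest to ours is due to Ceki\'c and Lefeuvre \cite{CL}. They proved that
smooth {\em unitary} cocycles over a transitive Anosov flow are determined by their traces
along primitive closed orbits, and they asked about the non-unitary case.
All these comparison results restrict the growth of the cocycle, or of its blocks
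in a dominated splitting, so that stable and unstable holonomies exist. Some
hypothesis is certainly needed: there are smooth triangular cocycles which have
conjugate periodic data and are not cohomologous \cite{S1}.

\vskip.2cm

Here we determine what \eqref{traces} means for arbitrary smooth cocycles, with no
restriction on their growth. It turns out that reducibility is the only obstruction to
cohomology. Throughout the paper {\em smooth} means $C^\infty$, and $f$ is a smooth
topologically transitive Anosov diffeomorphism of a closed connected manifold $M$.
Thus every nonempty invariant open set is dense. Cocycles which are compared are
both real or both complex.

\vskip.2cm

\noindent{\bf Definition.} A smooth cocycle on $E$ is {\em irreducible} if, over any
nonempty invariant open subset of $M$, its only smooth invariant subbundles are $0$ and $E$.

\begin{theorem}\label{main}
Let $\A$ and $\B$ be smooth cocycles over $f$ satisfying \eqref{traces}. If $\A$ is
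irreducible, then $\A$ and $\B$ are smoothly cohomologous on $M$. It is enough to assume
\eqref{traces} for the periodic points in some nonempty open set.
\end{theorem}

\noindent{\bf Remark.} Only smooth subbundles enter the definition, so an irreducible
cocycle may well be uniformly hyperbolic. A generic smooth matrix cocycle is
irreducible (Proposition \ref{generic}), and hence is determined by its periodic traces
among all smooth cocycles. The open sets in the definition cannot be avoided:
we give in Section \ref{sec-main} two non-cohomologous cocycles with conjugate periodic
data and with no proper continuous invariant subbundle over the whole of $M$.

\vskip.2cm

For general cocycles we have the following necessary and sufficient condition.

\begin{theorem}\label{factors}
Smooth cocycles $\A$ and $\B$ over $f$ satisfy \eqref{traces} for the periodic points in
some nonempty open set if and only if, over some open dense invariant set $U$, they have
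smooth invariant flags whose successive quotients are, after reordering, smoothly
cohomologous over $U$.
\end{theorem}

We say that a cocycle has {\em constant periodic eigenvalues} $\mu_1,\dots,\mu_d\in\CC$ if
the eigenvalues of $\A(p,n)$, listed with multiplicity, are $\mu_1^n,\dots,\mu_d^n$
whenever $f^np=p$. Such a cocycle has a H\"older splitting according to the moduli
$|\mu_i|$, by a theorem of DeWitt and Gogolev \cite{DG}. This splitting need not be
smooth, but a smooth flag always exists.

\begin{theorem}\label{triangular}
A smooth complex cocycle over $f$ with constant periodic eigenvalues is smoothly
cohomologous on $M$ to an upper triangular matrix cocycle with constant diagonal.
\end{theorem}

For the derivative cocycle this leads to a case of the conjectured classification of
Anosov diffeomorphisms. In contrast with \cite{BM}, we need no pinching of the spectrum.
In contrast with the smooth rigidity theorems of \cite{DG,KS,W}, the manifold is not
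given in advance.

\begin{theorem}\label{infranil}
If $Df$ has constant periodic eigenvalues, then $f$ is topologically conjugate to a
hyperbolic affine automorphism of an infranilmanifold.
\end{theorem}

We derive these results from a theorem on all polynomial relations satisfied by the
periodic data. It uses the smooth version of Zimmer's algebraic hull \cite{Z,Fer}.

\vskip.2cm

\noindent{\bf Definition.} Let $\A$ be a smooth cocycle on a real bundle $E$ of rank $d$.
An {\em invariant structure} is a smooth $\A$-invariant principal $G$-subbundle of the
frame bundle of $E$ over a nonempty invariant open set $U$, where $G$ is a Zariski closed
subgroup of $GL(d,\R)$. It is a {\em hull} if it contains no invariant structure with a
smaller group, even over a smaller open set. For $x\in U$ we denote by $G_x\subset GL(E_x)$
the group which preserves the fiber of the structure.

\vskip.2cm

By the descending chain condition, every invariant structure contains a hull.
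Clearly $\A(p,n)\in G_p$ if $p=f^np\in U$.

\begin{theorem}\label{density}
Let $\A$ be a smooth real cocycle over $f$ with a hull over $U$, and let $O\subset M$ be open.
Let $\Phi:\End E\to\R$ be a smooth function which is a polynomial of bounded degree on the
fibers. If $\Phi(\A(p,n))=0$ for all $p=f^np\in O$, $n\in\N$, then $\Phi$ vanishes on $G_x$
for every $x\in O\cap U$.
\end{theorem}

The periodic points of $f$ are the intersections of the diagonal in $M\times M$ with the
graphs of the iterates of $f$, and these graphs are permuted by the Anosov diffeomorphism
$f^{-1}\times f$. This observation reduces Theorem \ref{density} to our last result, which
produces a smooth invariant subbundle from a countable set of orthogonality relations.

\begin{theorem}\label{separation}
Let $F$ be a smooth transitive Anosov diffeomorphism of a closed connected manifold $X$ and let
$\D$ be a smooth cocycle over $F$ on a real bundle $V$. Let $\Gamma_i$ and $\Sigma_j$ be
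finitely many closed submanifolds with $T\Gamma_i\oplus E^s=TX$ and $T\Sigma_j\oplus E^u=TX$
along them. Let $a^i$ be a smooth section of $V$ over $\Gamma_i$ and $b^j$ a smooth section
of $V^*$ over $\Sigma_j$. Suppose that for all $i,j$
\begin{equation}\label{orth}
\pr{b^j(F^nz)}{\D(z,n)\,a^i(z)}=0\qquad\text{if } z\in\Gamma_i,\ F^nz\in\Sigma_j,\ n\ge0 .
\end{equation}
Then there is a smooth invariant subbundle $L\subset V$ over an open dense invariant set
$\Omega$ which contains each $a^i$ on $\Gamma_i\cap\Omega$ and is annihilated by each $b^j$ on
$\Sigma_j\cap\Omega$.
\end{theorem}

\noindent{\bf Remark.} Our substitute for bunching is the fact that all derivatives of the
$n$-th iterate of $a^i$ are $O(e^{Kn})$, with $K$ independent of the order of the derivative.
At exponentially small scales, interpolation of high enough degree therefore gains more than the
cocycle can lose. Interpolation on grids of stable and unstable plaques comes from
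Journ\'e \cite{J}, the construction of auxiliary polynomials by counting dimensions is
Siegel's, and the inequality of Lasota--Yorke type in Lemma \ref{compact} is of the kind used
in \cite{GL}. The use of characters in this problem goes back to \cite{P,CL}.
Our method needs derivatives of high order and gives no result for H\"older cocycles.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Cocycles along iterated submanifolds}\label{sec-prelim}

In this section and the next, $X,F,V,\D$ are as in Theorem \ref{separation} and $d$ is the rank
of $V$. We recall that $F$ is topologically mixing. For the standard hyperbolic theory
we refer to \cite{KH}.

\subsection{Iterates of submanifolds and sections}

We fix an adapted metric on $X$, a number $\la>0$ with $\|DF|E^s\|<e^{-\la}$ and
$\|DF^{-1}|E^u\|<e^{-\la}$, and a H\"older exponent $\kappa\in(0,1/2]$ for $E^s$ and $E^u$.
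We also fix a metric on $V$ and $K\ge1$ such that $e^{K-1}$ bounds the norms of the maps induced by
$\D(x,\pm1)$ on all exterior powers of $V$ and $V^*$.

A {\em $u$-manifold} $\Gamma$ is either a closed submanifold with $T\Gamma\oplus E^s=TX$, or a smooth
closed disc of full dimension in an unstable leaf. Its {\em core} $\Gamma^\circ$ is $\Gamma$ in the
first case, and a smaller concentric open disc in the second. For a section $a$ over $\Gamma$ we
denote by $a_n$ its image under the cocycle, which is a section over $F^n\Gamma$.
Replacing $F$ by $F^{-1}$ we define $s$-manifolds $\Sigma$ and sections $b_{-n}$ over $F^{-n}\Sigma$.
The same notation is used for subbundles. Sections or subbundles of $V$ over $\Gamma$ and of
$V^*$ over $\Sigma$ are called {\em orthogonal} if they satisfy \eqref{orth}.
Every statement below has a version for $F^{-1}$, which we use freely.

We need three standard facts.

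\begin{itemize}
\item[(a)] The manifolds $F^n\Gamma$, $n\ge0$, are locally graphs with uniform bounds on derivatives
of each order, and their tangent spaces are $O(e^{-\la n})$-close to $E^u$. For $q\le n$, the
derivatives of each positive order of $F^{-q}$ along $F^n\Gamma$ are $O(e^{-\la q})$. The same bounds hold
uniformly on all unstable leaves.
\item[(b)] If $a$ is a smooth section over $\Gamma$ of an exterior power of $V$ or $V^*$, then
the derivatives of $a_n$ of order $j\ge0$ are bounded by $C_je^{Kn}$.
\item[(c)] If $\Gamma'\subset\Gamma$ is nonempty and relatively open, then $F^n\Gamma'$ is
$O(e^{-\la n})$-dense in $X$. For all large $n$ it meets any given nonempty open subset of an $s$-manifold.
\end{itemize}

Fact (a) is the graph transform estimate. For (b), write $a_n$ as a product of $n+1$
factors, which have bounded derivatives by (a). Its $j$-th derivative is a sum of
$O(n^j)$ terms of size $O(e^{(K-1)n})$. For (c), mixing and local product structure give
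$n_0$ such that $F^{n_0}\Gamma'$ meets the local stable manifold of every point. Applying this
to $F^{n_0-n}y$ we find a point of $F^n\Gamma'$ at distance $O(e^{-\la n})$ from $y$.
The last assertion follows by transversality.

\subsection{Boxes and plaques}

For a small scale $\de>0$ we put
$$
\theta=\de^\kappa,\qquad n(\de)=\lceil 4\la^{-1}\log(1/\de)\rceil ,
$$
and we fix $H\ge1$ such that
\begin{equation}\label{H}
e^{8Kn(\de)}\le\de^{1-H}\qquad\text{for all small }\de .
\end{equation}
By (c), the set $F^{n(\de)}\Gamma^\circ$ is $\de^3$-dense. From now on, constants may depend on the
finitely many manifolds and sections being iterated, on degrees of polynomials and on
orders of derivatives. {\em They do not depend on $\de$, on the location in $X$, or on the iterate.}
The scale $\de$ is always taken small in terms of these constants.

We fix a finite atlas of $X$ with orthonormal trivializations of $V$. In a chart containing $x$
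well inside, we use the affine coordinates $(\xi,\eta)\mapsto x+\de(\xi+\eta)$, where $\xi\in E^u_x$ and
$\eta\in E^s_x$ are written in orthonormal bases. We call this coordinate system the {\em box of
scale $\de$} at $x$. The {\em unit box} is the set $|\xi|,|\eta|\le1$. For boxes centered in a given small
open set we use a single chart.

A {\em plaque of $\Gamma$ of generation $n$}, or a $u$-plaque, is a graph
$$
\{\eta=g(\xi):\ |\xi|\le3\},\qquad |g(0)|\le2,
$$
which is contained in $F^n\Gamma$ and meets $F^n\Gamma^\circ$. We allow only the generations
$n(\de)\le n\le5n(\de)$ if $\Gamma$ is closed, and $0\le n\le5n(\de)$ if $\Gamma$ is a disc in a leaf.
For these $n$, each point of $F^n\Gamma^\circ$ with $|\xi|\le3$, $|\eta|\le1$ lies on a plaque.
The $s$-plaques are defined symmetrically. Functions on a $u$-plaque are regarded as
functions of $\xi$, and those on an $s$-plaque as functions of $\eta$.
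By (a) we have $|Dg|\le C\theta$ and $|D^jg|\le C\de^{j-1}$ for $j\ge2$. Together with (b) this gives
\begin{equation}\label{plaque}
|D^jg|\le C\theta^j\quad(j\ge1),\qquad |D^ja_n|\le C\de^{-H}\theta^j\quad(j\ge0).
\end{equation}
In particular each $u$-plaque meets each $s$-plaque of the same box in exactly one point.

Let $\Pol_r$ be the space of polynomials of degree at most $r$ in $\xi$ and at most $r$ in $\eta$.
We use the same symbol for vector valued polynomials, and $\|P\|$ is the maximum of $|P|$ on the unit box.
At most $r$ derivatives can fall on the first factor of a monomial $\xi^\beta g(\xi)^\gamma$ without
killing it. Hence on any plaque $W$
\begin{equation}\label{poly}
|D^j(P|_W)|\le C\,\|P\|\,\theta^{\max\{j-r,\,0\}}\qquad\text{for }P\in\Pol_r .
\end{equation}

For each $m\ge0$ we fix finite sets $Z^u_m$ and $Z^s_m$ in the open unit balls of the $\xi$ and $\eta$ spaces
on which polynomials of degree at most $m$ interpolate arbitrary data uniquely. An {\em $m$-grid} of
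$u$-plaques consists of one plaque of generation $n(\de)$ within $O(\theta)$ of $\{\eta=\zeta\}$ for
each $\zeta\in Z^s_m$. Grids of $s$-plaques are defined using $Z^u_m$. By density, every $u$- or
$s$-manifold has an $m$-grid in every box.

Let $h$ be a smooth function on a $u$-plaque $W$, and let $Z\subset W$ be a set whose $\xi$-coordinates form an
$O(\theta)$-perturbation of $Z^u_m$. For example, $Z$ may be the intersection of $W$ with an $m$-grid of
$s$-plaques. Comparing $h$ with its Taylor polynomial we get
\begin{equation}\label{interp}
\|h\|_{C^m(W)}\le C\,\big(\max_Z|h|+\max_W|D^{m+1}h|\big).
\end{equation}

\subsection{Functions matched at the intersections}

Let $\Gamma$ and $\Sigma$ be discs in an unstable and a stable leaf. A {\em matched function} $\ph$ is
a collection of smooth vector valued functions on parts of the discs $F^n\Gamma$ and $F^{-n}\Sigma$,
$n\ge0$, such that those of the first family agree with those of the second at common points.
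The next two lemmas are a quantitative form of Journ\'e's lemma.

\begin{lemma}\label{onebox}
Suppose that a matched function satisfies $|D^j\ph|\le B\theta^j$, $0\le j\le m+1$, on all plaques of
generation at most $n(\de)$ in a box. Then there is $P\in\Pol_m$ with $\|P\|\le CB$ and
$|\ph-P|\le CB\theta^{m+1}$ on all these plaques. The polynomial depends linearly on $\ph$
and equals $\ph$ if $\ph$ is constant.
\end{lemma}

\begin{proof}
Starting with $\ph_0=\ph$, we construct $\ph_{i+1}=\ph_i-P_i$ with $P_i\in\Pol_i$ so that
$$
|D^j\ph_i|\le CB\,\theta^{\max\{i,j\}},\qquad 0\le j\le m+1 .
$$
Suppose this holds for some $i\le m$. Take $i$-grids of both kinds. Their intersection points
form a small perturbation of $Z^u_i\times Z^s_i$, so there is a unique $P_i\in\Pol_i$ equal to $\ph_i$
at these points, and $\|P_i\|\le CB\theta^i$. By \eqref{poly}, the required bound for $\ph_{i+1}$ holds when
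$j\ge i+1$. For $j\le i$ it follows from \eqref{interp} on the plaques of the grids, as $\ph_{i+1}$
vanishes at their intersections. Any other plaque crosses the grid of the opposite kind, so a
second use of \eqref{interp} gives the bound there. We take $P=P_0+\dots+P_m$.
\end{proof}

\begin{lemma}\label{smooth}
Let $O$ be a small open set, $\de_{i+1}=\de_i^2$, and $\theta_i=\de_i^\kappa$. Suppose that a matched function
satisfies $|D^j\ph|\le C_j\de_i^{-H}\theta_i^j$, for all $i\ge1$ and $j\ge0$, on the plaques of generation at most
$n(\de_i)$ in the boxes of scale $\de_i$ centered in $O$. Then there is a smooth function on $O$ which
agrees with $\ph$ on $O\cap F^n\Gamma^\circ$ and on $O\cap F^{-n}\Sigma^\circ$ for all $n\ge0$.
\end{lemma}

\begin{proof}
Fix $N$. For large $i$ and $x\in O$, Lemma \ref{onebox} gives polynomials $P_{x,i}$ of bounded degree with
$|\ph-P_{x,i}|\le C\de_i^N$ on the above plaques. Choose a partition of unity $\{\psi_{x,i}\}_x$ on $O$
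of bounded multiplicity, with $\psi_{x,i}$ supported in the half-size box of scale $\de_i$ at $x$ and with $j$-th
derivatives $O(\de_i^{-j})$ in the fixed chart. Put $\Psi_i=\sum_x\psi_{x,i}P_{x,i}$.

If the supports of $\psi_{x,i}$ and $\psi_{y,i+1}$ meet, then the unit box of scale $\de_i^2$ at $y$ lies
in the unit box of scale $\de_i$ at $x$. In the smaller box the polynomial $P_{y,i+1}-P_{x,i}$ is
$O(\de_i^N)$ on the $\de_i^3$-dense set $F^{n(\de_i)}\Gamma^\circ$. As its degree is bounded, its $j$-th
derivatives in the fixed chart are $O(\de_i^{N-2j})$ throughout that box. Therefore
$$
\Psi_{i+1}-\Psi_i=\sum_{x,y}\psi_{x,i}\,\psi_{y,i+1}\,(P_{y,i+1}-P_{x,i})
$$
is $O(\de_i^{N-2j})$ in $C^j(O)$, and $\Psi_i$ converges in $C^j$ for $2j<N$. The limit agrees with $\ph$
on the iterates of the cores. These are dense, so the limit does not depend on $N$ and is smooth.
\end{proof}

\begin{proposition}\label{extension}
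A smooth invariant section of $V$ over a nonempty invariant open set extends to a smooth
invariant section over $X$.
\end{proposition}

\begin{proof}
Take $\Gamma$ and $\Sigma$ inside the open set. In a trivialization the section is a matched function,
and by invariance it satisfies \eqref{plaque}. So Lemma \ref{smooth} applies near every point of $X$.
The resulting smooth sections agree with the given one on a dense set, and thus define the extension.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{separation}}\label{sec-sep}

We first construct $L$ along one stable and one unstable disc. This uses two lemmas.
The first turns exact relations along a stable disc into approximate polynomial relations on
every box. The second turns approximate relations back into exact ones.

\begin{lemma}\label{siegel}
Let $S$ be a smooth subbundle of $V^*$ of rank $k$ over a disc $\Sigma$ in a stable leaf, and let $R>0$.
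There exist $r$ and $c>0$ such that in every box of small scale $\de$ there are $V^*$-valued polynomials
$P_1,\dots,P_k\in\Pol_r$ with
$$
\|P_i\|\le1,\qquad \|P_1\wedge\dots\wedge P_k\|\ge c,
$$
and with the following property. If a smooth section $a$ of $V$ over a $u$-manifold is orthogonal to $S$,
then $|\pr{P_i}{a_n}|\le C\de^R$ on all plaques of this $u$-manifold.
\end{lemma}

\begin{proof}
We may assume $k\ge1$. Choose an integer $j$ with $\kappa j\ge R+3H$. The dimension $N_r$ of the space of scalar
polynomials $\Pol_r$ is a polynomial in $r$. So we can choose $r$ such that, with $m=r+j$,
$$
(d-k)N_m<(d-k+1)N_r .
$$
Take a frame of $V$ over $\Sigma$ whose first $d-k$ vectors span the annihilator $S^\perp$, and let
$e_1,\dots,e_d$ be its image over $F^{-n(\de)}\Sigma$. This frame and its dual satisfy \eqref{plaque}.

Fix an $m$-grid of plaques of $\Sigma$. For a $V^*$-valued $P\in\Pol_r$ we require that
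$\pr P{e_i}=0$, $i\le d-k$, at the points of the grid with $\eta\in Z^s_m$. These are $(d-k)N_m$ linear conditions
on $dN_r$ unknowns. Hence the space $Y$ of solutions has dimension greater than $(k-1)N_r$.

Let $P\in Y$ and $\|P\|\le1$. By \eqref{plaque} and \eqref{poly}, the derivatives of order $m+1$ of
$\pr P{e_i}$ along the grid are $O(\de^{-H}\theta^j)$. So by \eqref{interp} we have
$\pr P{e_i}=O(\de^{-H}\theta^j)$ on the grid for $i\le d-k$. Let $W$ be a $u$-plaque carrying $a_n$. At its
intersections with the grid, $a_n$ is a combination of $e_1,\dots,e_{d-k}$ with coefficients $O(\de^{-2H})$.
Thus $\pr P{a_n}=O(\de^{-3H}\theta^j)$ at these points. The derivatives of order $m+1$ of $\pr P{a_n}$ along $W$
are $O(\de^{-H}\theta^j)$, and \eqref{interp} gives $\pr P{a_n}=O(\de^R)$ on $W$.

It remains to choose the $P_i$ in $Y$. If the span of $Y$ over the field of rational functions had
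dimension at most $k-1$, then the projection to some $k-1$ coordinates would be injective on it, and we would
have $\dim Y\le(k-1)N_r$. So every subspace of dimension $(k-1)N_r+1$ contains $k$ polynomials with nonzero
exterior product. Compactness of the Grassmannian of such subspaces gives a uniform $c$.
\end{proof}

We denote by $\iota(a)\omega$ the contraction of an exterior form $\omega$ with a vector $a$.

\begin{lemma}\label{compact}
Let finitely many smooth sections $a$ of $V$ over $u$-manifolds be given. Suppose that for a sequence of
boxes of scales $\de\to0$ we have a graph $W$ over $|\eta|\le3$, which is either a plaque of a fixed
$s$-manifold or a piece of a stable leaf meeting the unit box, and a section $\omega$ of $\Lambda^kV^*$ over $W$
such that, uniformly in $\de$,
\begin{itemize}
\item[(i)] $\omega$ is decomposable at each point and bounded in each $C^j(W)$;
\item[(ii)] $|\omega(z)|\ge c>0$ at some $z\in W$ with $|\eta|\le1/2$;
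\item[(iii)] $|\iota(a_n)\omega|\le C\de^H$ at the intersections of $W$ with all plaques of the given $u$-manifolds.
\end{itemize}
Then over some disc in a stable leaf there is a smooth subbundle of $V^*$ of rank $k$ which is orthogonal
to the restrictions of all the sections $a$ to the cores.
\end{lemma}

\begin{proof}
Put $t_0=n(\de)$. For $t\ge t_0$ let $W_t$ be the intrinsic ball in $F^{-t}W$ about $F^{-t}z$ of a small
radius independent of $\de$. Then $FW_{t+1}\subset W_t$, and $F^tW_t$ lies in the part of $W$ with $|\eta|<1$.
Let $\omega_t$ be the pullback of $\omega$ to $W_t$ and let $m_t=\max|\omega_t|$. On $W_t$ we use the
unscaled $C^j$ norms. As in (b), using $e^{-\la t_0}\le\de$, we have
\begin{equation}\label{start}
\|\omega_{t_0}\|_{C^j}\le C_je^{Kt_0},\qquad\text{and also}\qquad m_t\ge c\,e^{-Kt}.
\end{equation}

The chain rule gives
$$
\|\omega_{t+q}\|_{C^j}\le C_j\,e^{(K-j\la)q}\,\|\omega_t\|_{C^j}+C_{j,q}\,\|\omega_t\|_{C^{j-1}} .
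$$
Let $j\la>4K$. We take $q$ large and use the inequality
$\|\cdot\|_{C^{j-1}}\le\e\|\cdot\|_{C^j}+C_\e\|\cdot\|_{C^0}$ to obtain
$\|\omega_{t+q}\|_{C^j}\le e^{-3Kq}\|\omega_t\|_{C^j}+C_j'm_t$. Iterating this,
\begin{equation}\label{LY}
\|\omega_t\|_{C^j}\le C_j''\Big(e^{-3K(t-t_0)}e^{Kt_0}+\sum_{i=t_0}^te^{-3K(t-i)}m_i\Big).
\end{equation}
Now choose $t\in[t_0,4t_0]$ which maximizes $e^{2Kt}m_t$. This choice does not depend on $j$. We have
$m_i\le e^{2K(t-i)}m_t$ for $t_0\le i\le t$, and comparison with the time $4t_0$ in \eqref{start} gives
\begin{equation}\label{mt}
m_t\ge c\,e^{4Kt_0-2Kt}\ge c\,e^{-4Kt_0}.
\end{equation}
Hence the right side of \eqref{LY} is $O(m_t)$, and $\omega_t/m_t$ is bounded in every $C^j$.

Along a subsequence, the discs $W_t$ converge smoothly to a disc $W_\infty$ tangent to $E^s$, and
$\omega_t/m_t$ converges to a smooth, pointwise decomposable section $\omega_\infty$ with $\max|\omega_\infty|=1$.
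Let $a$ be one of the given sections, over $\Gamma$, and let $y\in F^n\Gamma^\circ$ be an interior point of
$W_\infty$, with $n\ge0$ fixed. By transversality $y$ is a limit of points $y_\de\in W_t\cap F^n\Gamma^\circ$.
For small $\de$ the point $F^ty_\de\in W$ lies on a plaque of generation $t+n\in[t_0,5t_0]$. By (iii), \eqref{mt}
and \eqref{H},
$$
m_t^{-1}\,|\iota(a_n)\,\omega_t|(y_\de)\le Ce^{4Kt_0}e^{Kt}\de^H\le C\de .
$$
So $\iota(a_n)\omega_\infty=0$ at $y$. On a small interior disc where $\omega_\infty\ne0$, this form defines
the required subbundle.
\end{proof}

\begin{proposition}\label{discs}
Under the assumptions of Theorem \ref{separation} there are a smooth subbundle $S\subset V^*$ over a disc
$\Sigma$ in a stable leaf and a smooth subbundle $T\subset V$ over a disc $\Gamma$ in an unstable leaf,
whose ranks add up to $d$, such that $S$ is orthogonal to $T$ and to all $a^i$, and $T$ is orthogonal to all $b^j$.
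\end{proposition}

\begin{proof}
Among the smooth subbundles of $V^*$ over discs in stable leaves which are orthogonal to all $a^i$, choose one,
$S$ over $\Sigma$, of the largest rank $k\ge0$. In a box of scale $\de$ take $P_1,\dots,P_k$ from
Lemma \ref{siegel} with $R=4H$, and put $\Pi=P_1\wedge\dots\wedge P_k$, with $\Pi=1$ if $k=0$.
Let $b$ be one of the $b^j$ or a member of a fixed frame of $S$. We claim that on all plaques carrying an
iterate of $b$
\begin{equation}\label{gap}
|b_{-n}\wedge\Pi|\le C\de^H .
\end{equation}

Let $W$ be such a plaque. By \eqref{plaque} and \eqref{poly}, the restrictions of $b_{-n}$ and $P_l$ to $W$ differ by
$O(\de^{4H})$ from their Taylor polynomials $\tilde b$ and $\tilde P_l$ in $\eta$ of some fixed degree. The form
$$
\omega=\tilde b\wedge\tilde P_1\wedge\dots\wedge\tilde P_k
$$
is a polynomial in $\eta$ of bounded degree. At an intersection of $W$ with a plaque carrying an iterate of $a^i$,
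each factor of $\omega$ pairs with that iterate to $O(\de^{3H})$. Here we use that $b$ and $S$ are orthogonal to $a^i$.
Since $\tilde b=O(\de^{-H})$ and the other factors are bounded, the contraction of $\omega$ with the iterate is
$O(\de^{2H})$. Suppose that $\|\omega\|\ge\de^H$ for a sequence of plaques with $\de\to0$. Then $\omega/\|\omega\|$
satisfies the assumptions of Lemma \ref{compact}, since all norms on polynomials of bounded degree are equivalent.
The lemma gives a subbundle of rank $k+1$ orthogonal to all $a^i$, contrary to the choice of $k$.
Thus $\|\omega\|<\de^H$ for all small $\de$, which proves \eqref{gap}.

Using the volume form of the trivialization, we identify $\Pi$ with a pointwise decomposable polynomial
$*\Pi$ with values in $\Lambda^{d-k}V$. Then \eqref{gap} says that $\iota(b_{-n})(*\Pi)=O(\de^H)$.
Since $\|\Pi\|\ge c$, there is a point of the half-size box where $|\Pi|$ is bounded below. We restrict $*\Pi$
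to the unstable leaf through this point and apply Lemma \ref{compact} to $F^{-1}$ and the dual cocycle.
We obtain a subbundle $T\subset V$ of rank $d-k$ over an unstable disc, which is orthogonal to all $b^j$ and to
$S|\Sigma^\circ$. It remains to replace $\Sigma$ by a disc in its core.
\end{proof}

The iterates of $T$ and of $S^\perp$ coincide wherever they meet. The next proposition, applied to an
exterior power, shows that they fit together smoothly on an open set.

\begin{proposition}\label{lines}
Let $v^u$ and $v^s$ be nowhere vanishing smooth sections of $V$ over discs $\Gamma$ and $\Sigma$ in an unstable and
a stable leaf. Suppose that $v^u_n$ is proportional to $v^s$ on $F^n\Gamma\cap\Sigma$ for all $n\ge0$.
Then on some nonempty open set $O$ there is a smooth line subbundle which contains $v^u_n$ on $O\cap F^n\Gamma^\circ$
and $v^s_{-n}$ on $O\cap F^{-n}\Sigma^\circ$ for all $n\ge0$.
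\end{proposition}

\begin{proof}
On each plaque we write $v$ for the corresponding iterate of $v^u$ or $v^s$. Iterating covector fields
which take the value $1$ on $v^u$ and $v^s$, we get on each plaque a covector field $w$ with $\pr wv=1$.
Both $v$ and $w$ satisfy \eqref{plaque}, and so $|v|\ge\de^H/C$. We will find a constant unit covector $\ell$
such that Lemma \ref{smooth} applies to the matched function
$$
\ph=v/\pr\ell v .
$$
The difficulty is to keep the denominator away from zero, and we do this by induction on the scale.
Put $R=4H+1$.

\vskip.1cm
{\em Step 1: from a polynomial approximation to bounds on $\ph$.} Suppose that in a box of scale $\de$ a
$V$-valued polynomial $P$ of bounded degree satisfies
\begin{equation}\label{approx}
\|P\|\le C\de^{-1},\quad \dist(P,\R v)\le C\de^R\ \text{ on $u$-plaques of generation }n(\de).
\end{equation}
On any $s$-plaque, $P\wedge v=O(\de^{R-H})$ at the intersections with an $m$-grid of $u$-plaques. For large $m$,
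its derivatives of order $m+1$ obey the same bound by \eqref{plaque} and \eqref{poly}. So by \eqref{interp},
$P\wedge v=O(\de^{R-H})$ in every $C^j$, and hence $\dist(P,\R v)=O(\de^{R-2H})$ on all $s$-plaques.
Repeating the argument for $u$-plaques, we see that $P\wedge v=O(\de^{R-3H})$ in every $C^j$ on all plaques of
both kinds, up to generation $5n(\de)$.

Consider a region of the box where $\pr\ell P$ and its reciprocal are bounded in every $C^j$. On the parts of the
plaques in this region put
$$
Q=\frac{P}{\pr\ell P},\qquad h=\pr\ell v,\qquad e=v-hQ=\frac{\iota(\ell)(P\wedge v)}{\pr\ell P}.
$$
In every $C^j$ we have $Q=O(\de^{-1})$, $e=O(\de^{H+1})$ and $\pr we=O(\de)$. The identity
$$
h\,\pr wQ=1-\pr we
$$
now shows that $h$ does not vanish and that $1/h=O(\de^{-H-1})$ in every $C^j$. Therefore
$\ph=Q+e/h$ is defined and is $O(\de^{-1})$ in every $C^j$.

Let $\de'=\de^2$ and $\theta'=(\de')^\kappa\ge\de$, and consider a box of scale $\de'$ which lies in our region and in
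the unit box. Since $n(\de')\le2n(\de)$, its plaques of generation at most $n(\de')$ are contained in the plaques just
considered. Rescaling, we obtain on them
\begin{equation}\label{next}
|D^j\ph|\le C_j\,\de^{-1}\de^{j}\le C_j\,(\de')^{-1/2}(\theta')^j\qquad\text{for all }j\ge0 .
\end{equation}

{\em Step 2: the first scale.} Take any box of a small scale $\de_0$. We apply Lemma \ref{siegel} to the dual
cocycle, with $S=\R v^s$, with $R+H$ in place of $R$, and with $a$ running over a frame of the annihilator of $v^u$.
Completing this frame and using \eqref{plaque} for the dual frame, we get a polynomial $P$ with
$c\le\|P\|\le1$ which satisfies \eqref{approx}. Its degree is bounded, so there are a unit covector $\ell$ and a ball of
radius $c'$ in the unit box on which $\pr\ell P\ge c'$, where $c'>0$ does not depend on $\de_0$. Let $O\subset X$ be the
concentric ball of half the radius. By Step 1, \eqref{next} holds in all boxes of scale $\de_1=\de_0^2$ centered in $O$.

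\vskip.1cm
{\em Step 3: induction.} Let $\de_{i+1}=\de_i^2$, and fix $m$ with $\kappa(m+1)\ge R+1$. Suppose that
\begin{equation}\label{ind}
|D^j\ph|\le\de_i^{-1}\theta_i^j,\qquad 0\le j\le m+1,
\end{equation}
on the plaques of generation at most $n(\de_i)$ in the boxes of scale $\de_i$ centered in $O$. In each such box
Lemma \ref{onebox} gives $P\in\Pol_m$ satisfying \eqref{approx}, and $\pr\ell P=1$ because $\pr\ell\ph=1$. By Step 1,
\eqref{next} holds in the box of scale $\de_{i+1}$ with the same center. The constants $C_j$ obtained here and in Step 2
do not depend on $i$, $\de_0$ or $\ell$. Choose $\de_0$ so small that $C_j\le\de_1^{-1/2}$ for $j\le m+1$. Then \eqref{next}
implies \eqref{ind} at the same scale, and so both hold at all the scales $\de_i$, $i\ge1$.

By Lemma \ref{smooth}, $\ph$ extends to a smooth section on $O$. It satisfies $\pr\ell\ph=1$, and so it spans the
required line subbundle.
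\end{proof}

We can now finish the proof of Theorem \ref{separation}. Take $S$ and $T$ from Proposition \ref{discs}, and let $l$ be
the rank of $T$. We apply Proposition \ref{lines} to the cocycle on $\Lambda^lV$ and to sections spanning $\Lambda^lT$ and
$\Lambda^lS^\perp$. The resulting line is decomposable on a dense subset of $O$, hence on $O$. So it defines a smooth
subbundle $L\subset V$ over $O$ with
$$
L=T_n\ \text{ on } O\cap F^n\Gamma^\circ,\qquad L=S_{-n}^\perp\ \text{ on }O\cap F^{-n}\Sigma^\circ,\qquad n\ge0 .
$$
By the first equality and density, $\D(z,q)L(z)=L(F^qz)$ whenever $z$ and $F^qz$ are in $O$. Hence $L$ extends to a smooth
invariant subbundle over $\Omega=\bigcup_{q\in\Z}F^qO$.

Fix $q\in\Z$. By (c), the points $z$ with $F^nz\in\Sigma^\circ$ for some $n\ge|q|$ are dense in $\Gamma_i\cap F^{-q}O$.
At such a point $L(z)=S_{-n}^\perp(z)$, and this space contains $a^i(z)$. By continuity $L$ contains $a^i$ on
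$\Gamma_i\cap\Omega$. The symmetric argument with $T$ shows that $b^j$ annihilates $L$ on $\Sigma_j\cap\Omega$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{density}}\label{sec-density}

We begin by recalling a standard property of hulls.

\begin{lemma}\label{hull}
Let $\A$ have a hull over $U$ with group $G$, and let $\hat E$ be a direct sum of tensor powers of $E$.
A smooth invariant subbundle of $\hat E$ over a nonempty invariant open set $U'$ is preserved by $G_x$ at each
$x\in U\cap U'$.
\end{lemma}

\begin{proof}
Writing the subbundle in the frames of the hull gives a smooth $G$-equivariant map $\sigma$ from the hull over $U\cap U'$
to a Grassmannian, and $\sigma$ is invariant under $\A$. Since $f$ has a dense orbit, the image of $\sigma$ meets some
$G$-orbit and lies in its closure. Orbits of real algebraic actions are locally closed \cite{Z}, so $\sigma$ takes values in this
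orbit over a nonempty invariant open set. The preimage of a point of the orbit is then an invariant structure whose group
is the stabilizer of the point. By minimality the stabilizer is $G$. Thus the orbit is a fixed point and $\sigma$ is constant.
\end{proof}

Multiplying $\Phi$ by smooth functions with compact support in $O$, we may assume that $O=M$. Let $l$ bound the degree
of $\Phi$ and put $\hat E=\bigoplus_{j=0}^lE^{\otimes j}$. For a linear map $g$ between fibers of $E$, let $\hat g$ be the induced map
between fibers of $\hat E$. There is a smooth section $b$ of $(\End\hat E)^*$ with
$$
\Phi(g)=\pr{b(x)}{\hat g}\qquad\text{for }g\in\End E_x .
$$
We will apply Theorem \ref{separation} to
$$
X=M\times M,\qquad F(x,y)=(f^{-1}x,fy),\qquad V_{(x,y)}=\Hom(\hat E_x,\hat E_y),
$$
and to the cocycle $\D$ which sends $J\in V_{(x,y)}$ to $\hat\A(y,1)\,J\,\hat\A(f^{-1}x,1)$.
Since $f$ is mixing, $F$ is a transitive Anosov diffeomorphism. Its stable and unstable bundles are $E^u\times E^s$
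and $E^s\times E^u$. For each $n\in\Z$ the graph $\Gamma_n$ of $f^n$ is transverse to both of them, and it carries the section
$a^n(x,f^nx)=\hat\A(x,n)$. The cocycle $\D$ takes $a^n$ to $a^{n+2}$.

We regard $b$ as a section of $V^*$ over the diagonal $\Gamma_0$. The assumption on $\Phi$ says exactly that $b$ is orthogonal
to $a^1$ and $a^2$. Theorem \ref{separation} gives a smooth $\D$-invariant subbundle $L$ over an open dense $F$-invariant set
$\Omega$ which is annihilated by $b$. It contains $a^1$ and $a^2$, and hence all $a^n$, $n\in\Z$, over $\Omega$.

Next we obtain invariance in the second variable alone. Let $\mathcal L$ be the class of smooth $\D$-invariant subbundles,
over nonempty $F$-invariant open sets, which contain all $a^n$ over their domains. The intersection of two members of
$\mathcal L$, restricted to the open set where its rank is least, is again a member. By continuity, a member of the
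smallest rank is therefore contained in every other member over their common domain. In particular, the members of
the smallest rank glue to a single one, $L_0$, with the largest domain $\Omega_0$.
The map $(x,y)\mapsto(x,fy)$ and its lift $J\mapsto\hat\A(y,1)J$ commute with $F$ and $\D$, and take $a^n$ to $a^{n+1}$.
So they permute $\mathcal L$, and they preserve $\Omega_0$ and $L_0$.

By (c) applied to the diagonal, the points $x\in U$ with $(x,x)\in\Omega\cap\Omega_0$ are dense in $M$. Fix such an $x$.
Then $y\mapsto L_0(x,y)$ is a smooth invariant subbundle of a direct sum of copies of $\hat E$, over an invariant open
set containing $x$. By Lemma \ref{hull}, the space $L_0(x,x)$ is invariant under left multiplication by $\hat g$ for $g\in G_x$.
It contains $a^0(x,x)=\Id$. Hence $\hat g\in L_0(x,x)\subset L(x,x)$, and $\Phi(g)=0$ for all $g\in G_x$.
By continuity this holds for every $x\in U$. \qed

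%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{main} and Theorem \ref{factors}}\label{sec-main}

Let $\mathbb K$ be the field of scalars, and let $d$ and $d'$ be the ranks of $E$ and $E'$. The pairs of frames of $E$ and $E'$
form an invariant structure for the real cocycle underlying $\A\oplus\B$. We choose a hull in it, over a set $U$, with group
$$
G\subset GL(d,\mathbb K)\times GL(d',\mathbb K).
$$
Let $\rho$ and $\rho'$ be the two projections of $G$. Over $U$, the cocycles $\A$ and $\B$ are associated with the hull by these
representations. Thus subrepresentations give smooth invariant subbundles over $U$, and isomorphisms between subquotients
give smooth cohomologies over $U$.

Suppose that \eqref{traces} holds in an open set. We apply Theorem \ref{density} to the real and imaginary parts of the difference
of the traces of the two diagonal blocks. It gives
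$$
\tr\rho(g)=\tr\rho'(g)\qquad\text{for all }g\in G .
$$
In characteristic zero, finite dimensional representations of a group with the same character have the same composition factors.
So composition series of $\rho$ and $\rho'$ give the flags required in Theorem \ref{factors}. Conversely, such flags clearly yield
\eqref{traces} for $p\in U$. This proves Theorem \ref{factors}.

If $\A$ is irreducible then so is $\rho$, and hence $\rho'$ is isomorphic to $\rho$. We obtain a smooth cohomology $C$ over $U$.
The maps $C$ and $C^{-1}$ are invariant sections for the cocycles induced on $\Hom(E',E)$ and $\Hom(E,E')$. By Proposition
\ref{extension} both extend smoothly to $M$, and by continuity the extensions are inverse to each other.
This proves Theorem \ref{main}. \qed

\vskip.2cm

We now justify the remark after Theorem \ref{main}.

\begin{proposition}\label{generic}
The generators of irreducible cocycles form a residual subset of $C^\infty(M,GL(d,\mathbb K))$.
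\end{proposition}

\begin{proof}
For a periodic point $p=f^np$ and $K,R\in\N$, fix $r$ with $r\la>2K$, where $\la$ is as in Section \ref{sec-prelim} for $f$.
Let $Y(p,K,R)$ be the set of generators with $\|\A(x,\pm1)\|\le e^K$ for which there is a field $L$ of proper nonzero subspaces on the
open ball of radius $1/R$ about $p$, with $C^{r,1}$ norm at most $R$, which is invariant under all returns to the ball.
These countably many sets are closed and contain all reducible cocycles.

Suppose that one of them has interior. Choose $\A$ in the interior such that $\A(p,n)$ has simple eigenvalues and no ratio of two
of them is a product of at most $r$ eigenvalues of $D_pf^n$. There are finitely many possibilities for $L(p)$. By the absence of
resonances, $L(p)$ and the invariance equation determine the $r$-jet of $L$ at $p$. The jet determines $L$ on small local stable and
unstable manifolds of $p$, since the distance between two invariant fields with the same jet is $O(e^{(2K-r\la)t})$ there for arbitrarily
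large $t$. So there are finitely many possibilities for $L$ on each local manifold, and they depend only on $\A$ near the first $n$ iterates of
these manifolds.

Take a homoclinic orbit segment from the local unstable manifold to the local stable one which has a point outside these iterates.
A small perturbation of $\A$ near this point makes the product along the segment take none of the possible subspaces at its start to a
possible subspace at its end. The perturbed cocycle is not in $Y(p,K,R)$, a contradiction.
\end{proof}

\noindent{\bf Example.} Let $f$ be the automorphism of $\T^2$ given by a hyperbolic matrix $A_0\in SL(2,\Z)$. Take a smooth
$v:\T^2\to\CC^2$ with $v(x)=x$ near $0$ and with no other zeros; the imaginary part of $v$ can be used to remove them. On
$\T^2\setminus\{0\}$ choose a smooth $g(x)\in SL(2,\CC)$ with first column $v(x)$. For a smooth complex function $\alpha$ on $\T^2\setminus\{0\}$ put
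$$
A_\alpha(x)=g(fx)\begin{pmatrix}1&\alpha(x)\\0&1\end{pmatrix}g(x)^{-1}.
$$
Since $A_0v(x)=v(fx)$ near $0$, we can prescribe $\alpha$ near $0$ so that $A_\alpha=A_0$ there. Then $A_\alpha$ generates a smooth cocycle on $\T^2$.
By adding generic multiples of nonnegative functions which vanish near $0$, we find two such functions $\alpha$ and $\beta$ whose sums over the
periodic orbits other than $0$ are all nonzero and have nonconstant ratio.

The two cocycles have conjugate periodic data, since the return maps are equal at $0$ and are nontrivial unipotents elsewhere. A continuous
invariant line must equal $\CC v$ at the periodic points other than $0$, and hence on $\T^2\setminus\{0\}$. This line has no limit at $0$, so there is
no such line field on $\T^2$. Similarly, a continuous cohomology $C$ would preserve $\CC v$. The diagonal entries of the triangular matrix $g^{-1}Cg$ would be
$f$-invariant, hence constant, and then the periodic sums of $\alpha$ and $\beta$ would have constant ratio. Thus the cocycles are not cohomologous.

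%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{triangular} and Theorem \ref{infranil}}\label{sec-const}

A cocycle acts on sections by $(\A_*v)(fx)=\A(x,1)v(x)$. We denote by $\Fin(E)$ the space of smooth sections over $M$ which lie in a finite
dimensional $\A_*$-invariant space.

\begin{lemma}\label{finite}
Let $\A$ be a smooth real or complex cocycle on $E\ne0$ with constant periodic eigenvalues $\mu_1,\dots,\mu_d$. Then $\Fin(E)\ne0$, and a nonzero
element of $\Fin(E)$ vanishes nowhere. For any invariant subspace of $\Fin(E)$, the eigenvalues of $\A_*$ on it form a sublist of the $\mu_i$,
and the quotient of $E$ by the subbundle it spans has the remaining $\mu_i$ as constant periodic eigenvalues.
\end{lemma}

\begin{proof}
It suffices to treat the complex case. Let $\B$ be the constant diagonal cocycle with entries $\mu_i$. In Section \ref{sec-main} we can then choose the
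hull so that $\rho'$ is diagonal. Hence $\rho$ has a one-dimensional subrepresentation isomorphic to a diagonal entry of $\rho'$. This gives a nonzero
smooth section $v$ over $U$ with $\A_*v=\mu_iv$ for some $i$. It extends to $M$ by Proposition \ref{extension}, applied to $\mu_i^{-1}\A$. So $\Fin(E)\ne0$.

By \cite[Theorems 1.3 and 3.10]{DG}, a H\"older cocycle with constant periodic exponents has a dominated splitting at each gap between them.
So there is a H\"older invariant splitting $E=\bigoplus E_\chi$ such that all periodic exponents on $E_\chi$ equal $\chi$. By \cite[Theorem 1.3]{K}, for every $\e>0$
\begin{equation}\label{growth}
c_\e^{-1}e^{\chi n-\e|n|}|u|\le|\A(x,n)u|\le c_\e e^{\chi n+\e|n|}|u|,\qquad u\in E_\chi(x),\ n\in\Z .
\end{equation}
Write $v\in\Fin(E)$ as $\sum v_\chi$, where $v_\chi$ is a sum of generalized eigenvectors of $\A_*$ with eigenvalues of modulus $e^\chi$. Then
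$\|\A_*^nv_\chi\|_{C^1}=O(e^{\chi n+\e|n|})$ for $n\in\Z$, so by \eqref{growth} the section $v_\chi$ takes values in $E_\chi$. Suppose that $v(z)=0$.
Then $v_\chi(z)=0$ for each $\chi$, and $\A_*^nv_\chi$ vanishes at $f^nz$. For $y$ in the stable leaf of $z$ and $n\to\infty$ we get
$$
|\A(y,n)v_\chi(y)|=|(\A_*^nv_\chi)(f^ny)|=O(e^{(\chi+\e-\la)n}).
$$
For $2\e<\la$ this and \eqref{growth} force $v_\chi(y)=0$. The stable leaf is dense, so $v=0$.

Thus an invariant subspace of $\Fin(E)$ spans a smooth trivial subbundle on which the cocycle is constant, with eigenvalues $\nu_j$, say. For all large $n$ the
map $f^n$ has a fixed point, so the $\nu_j^n$ form a sublist of the $\mu_i^n$. If $n$ is a large prime, then $z\mapsto z^n$ is injective on the finite set of all
$\mu_i$ and $\nu_j$. The last assertion follows.
\end{proof}

To prove Theorem \ref{triangular}, take an eigenvector of $\A_*$ in $\Fin(E)$, pass to the quotient by the line it spans, and repeat. Smooth lifts of these
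sections to $E$ form a global frame in which the cocycle is upper triangular with constant diagonal. \qed

\vskip.2cm

For Theorem \ref{infranil} we use the lemma to build a tower of nilpotent Lie foliations. If $\F$ is a smooth foliation, we call a section of its normal
bundle {\em basic} if it is parallel for the Bott connection $\nabla_XY=[X,Y]\bmod T\F$, $X\in T\F$. This connection is flat, and the basic sections form a Lie algebra.

\begin{proposition}\label{tower}
If $Df$ has constant periodic eigenvalues, then there are smooth invariant foliations $\F_0\subset\dots\subset\F_k$, with $T\F_0=0$ and $T\F_k=TM$, such that each
$T\F_j/T\F_{j-1}$ is trivialized by a nilpotent Lie algebra $\n_j$ of basic sections for $\F_{j-1}$. The map $f_*$ acts on $\n_j$ as a hyperbolic automorphism.
\end{proposition}

\begin{proof}
We first make an algebraic observation. Let $\n$ be a finite dimensional real Lie algebra with a hyperbolic automorphism $f_*$. Let $Y$ be a finite dimensional $\n$-module
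with an invertible map $f_*$ such that $f_*(X\cdot y)=f_*X\cdot f_*y$. After complexification, an element of the generalized $\mu$-eigenspace of $\n$ takes the generalized
$\nu$-eigenspace of $Y$ into that of $\mu\nu$. As $|\mu|\ne1$, it acts nilpotently. These elements span the algebra and form a set closed under brackets. By Jacobson's theorem
\cite[Chapter II]{Ja}, a set of nilpotent operators which is closed under brackets is strictly triangular in some basis. Thus $\n$ annihilates a nonzero vector of $Y$ if $Y\ne0$.
Taking $Y=\n$, we also see that $\n$ is nilpotent.

Suppose that $\F_0,\dots,\F_j$ have been constructed and that $Q=TM/T\F_j\ne0$ has constant periodic eigenvalues. Let $Y_i$, $0\le i\le j$, be the space of those elements of $\Fin(Q)$
which are parallel along $\F_i$ for the Bott connection of $\F_j$. By Lemma \ref{finite}, $Y_0$ is nonzero and finite dimensional. For $1\le i\le j$, $X\in\n_i$ and $y\in Y_{i-1}$ put
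$X\cdot y=\nabla_{\tilde X}y$, where $\tilde X$ is a lift of $X$ to $T\F_i$. The result does not depend on the lift. It is parallel along $\F_{i-1}$, because $\nabla$ is flat and
$[\tilde X,T\F_{i-1}]\subset T\F_{i-1}$. It belongs to $\Fin(Q)$, because the operation is bilinear and commutes with $f_*$. By flatness $Y_{i-1}$ is an $\n_i$-module, and $Y_i$ is the
subspace annihilated by $\n_i$. By the observation all $Y_i$ are nonzero.

Put $\n_{j+1}=Y_j$. This is the space of all basic sections in $\Fin(Q)$, so it is a Lie algebra. By Lemma \ref{finite} it trivializes a subbundle of $Q$, the quotient has constant
periodic eigenvalues, and $f_*$ is hyperbolic on $\n_{j+1}$. So $\n_{j+1}$ is nilpotent. The preimage of the subbundle in $TM$ is involutive and defines $\F_{j+1}$.
\end{proof}

We now prove Theorem \ref{infranil}. Fix a periodic point $p=f^qp$. Let $\Lambda_j$ be the leaf of $\F_j$ through $p$, let $\Delta_j=\pi_1(\Lambda_j,p)$, and let $\phi$ denote the
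automorphisms of these groups induced by $f^q$. Let $N_j$ be the simply connected Lie group with Lie algebra $\n_j$.

We follow the usual description of Lie foliations \cite{Fed}. The projection $T\Lambda_j\to T\F_j/T\F_{j-1}\cong\n_j$ is a $1$-form which satisfies the Maurer--Cartan equation. It defines a
developing map $D:\tilde\Lambda_j\to N_j$ on the universal cover, which takes the base point to the identity $e$, and a holonomy homomorphism $h_j:\Delta_j\to N_j$. Choose lifts $\tilde X$ of the elements
$X\in\n_j$ to $T\F_j$, linearly in $X$. These vector fields are defined on the closed manifold $M$, so they are complete, and $D$ takes them to left invariant fields. Since
$\exp:\n_j\to N_j$ is a diffeomorphism, their time one maps give a diffeomorphism $D^{-1}(e)\times\n_j\to\tilde\Lambda_j$. Hence $D^{-1}(e)$ is connected and simply connected, and so it is the
universal cover of $\Lambda_{j-1}$. Its stabilizer in $\Delta_j$ is the kernel of $h_j$. We conclude by induction that $\tilde\Lambda_j$ is contractible and that there are exact sequences
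$$
1\to\Delta_{j-1}\to\Delta_j\xrightarrow{\ h_j\ }N_j .
$$
Here $h_j$ intertwines $\phi$ with a hyperbolic automorphism of $N_j$.

In particular $M$ is aspherical and $\Delta=\Delta_k=\pi_1(M)$ is solvable. A solvable Poincar\'e duality group is polycyclic \cite{Bi}, so each $\Delta_j/\Delta_{j-1}$ is a finitely generated torsion free
nilpotent group. No positive power of $\phi$ fixes a nontrivial element of it. Hence $\phi$ has no root of unity as an eigenvalue on its rational Malcev algebra. This has the following consequence.
\begin{itemize}
\item[($*$)] If $\Delta'\subset\Delta$ is $\phi$-invariant and of finite index, then no positive power of $\phi$ fixes a nonzero homomorphism $\Delta'\to\R$.
\end{itemize}
Indeed, take the least $j$ for which the homomorphism is nonzero on $\Delta'\cap\Delta_j$. It then defines a nonzero functional on the Malcev algebra of $\Delta_j/\Delta_{j-1}$, which would be fixed as well.

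Consider the integer representation $\tau$ of $\Delta$ by conjugation on the direct sum of the quotients of its derived series, modulo torsion. By the Lie--Kolchin theorem, $\tau$ is triangular over $\CC$ on a
subgroup $\Delta'$ of finite index, which we may take to be characteristic. Since $\tau\circ\phi$ is isomorphic to $\tau$, the automorphism $\phi$ permutes the diagonal characters $\psi$ of $\Delta'$. By ($*$) we have
$\log|\psi|=0$ for each of them. By Kronecker's theorem their values are roots of unity, so their images are finite. Thus a subgroup of finite index acts unipotently in $\tau$ and trivially on the finite torsion
subgroups of the quotients. This subgroup is nilpotent.

We have shown that $M$ is a closed aspherical manifold with virtually nilpotent fundamental group. If $\dim M\ge4$, such a manifold is homeomorphic to an infranilmanifold \cite{FH,FQ}. By the theorem of Franks and Manning
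\cite{Fr,Ma}, which does not depend on the smooth structure, an Anosov diffeomorphism of it is topologically conjugate to a hyperbolic affine automorphism. If $\dim M\le3$, then $f$ has codimension one and is conjugate
to a toral automorphism by \cite{Fr,N}. This proves Theorem \ref{infranil}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
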